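\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\T{{\mathcal T}}

\begin{document}

\title[Weyl's law on families of hyperbolic surfaces]{Mean square results and $\Omega$-results for Weyl's law on families of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S(T)$ be the remainder in Weyl's law on a closed hyperbolic surface. Selberg showed that $S(T)=\Omega(T^{1/2}/\log T)$ on certain arithmetic surfaces, of which there are finitely many in each genus. We prove that fluctuations of almost this size occur on subsets of moduli space of bounded codimension: for every $\epsilon>0$ and every large genus there is a locus of codimension $O(1/\epsilon)$ on which every surface satisfies
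\[
S(T)=\Omega_{\pm}\big(T^{1/2-\epsilon}\big).
\]
In every genus $g\ge2$ we give an explicit locus of codimension three on which $S(T)=\Omega_\pm(T^{2/13})$ everywhere and $S(T)=\Omega_\pm(T^{1/5})$ generically. We also prove polynomial lower bounds for the mean square and the number variance. Hence the logarithmic spectral rigidity predicted by random matrix theory fails on continuous families of non-arithmetic surfaces.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Mean square and $\Omega$-results for the remainder in Weyl's law}
Let $\HH$ be the hyperbolic plane and $X=\Gamma\backslash\HH$ a closed connected oriented hyperbolic surface. Write the Laplace eigenvalues of $X$ as $\lambda_j=1/4+t_j^2$, with $t_j>0$ when $\lambda_j>1/4$. The remainder in Weyl's law is
\[
S(T)=S_X(T)=\#\{j:0<t_j\le T\}-\frac{\vol(X)}{2\pi}\int_0^T t\tanh(\pi t)\,dt .
\]
It differs from $\#\{j:\lambda_j\le 1/4+T^2\}-\vol(X)T^2/4\pi$ by a bounded function. The classical upper bound is $S(T)=O(T/\log T)$, see \cite{berard,hejhal,randol1}, and Randol \cite{randol2} conjectured that
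\begin{equation}\label{randolconj}
S(T)=O_\epsilon(T^{1/2+\epsilon})
\end{equation}
for every $\epsilon>0$. In the other direction there are two classical results, of very different strength.

\begin{theorem}[Hejhal \cite{hejhal}, Randol \cite{randol1}]
For every closed hyperbolic surface and every $\epsilon>0$,
\[
S(T)=\Omega\big((\log T)^{1/2-\epsilon}\big).
\]
\end{theorem}

\begin{theorem}[Selberg, see \cite{hejhal}]\label{selberg}
For certain arithmetic groups $\Gamma$ derived from quaternion algebras over $\Q$,
\[
S(T)=\Omega\big(T^{1/2}/\log T\big).
\]
\end{theorem}

Luo and Sarnak \cite{luosarnak} proved a counterpart of Theorem \ref{selberg} for the number variance of arithmetic surfaces. For non-arithmetic surfaces, the heuristics of Berry \cite{berry} and of Aurich, Bolte and Steiner \cite{abs} predict that the mean square of $S(T)$ and the number variance are $O(\log T)$. Jakobson, Polterovich and Toth \cite{jpt} conjectured the bound $O_\epsilon(T^\epsilon)$ for generic negatively curved surfaces.

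It is therefore natural to ask how large the set of surfaces with a polynomially large remainder is, and whether a non-arithmetic surface can come close to Selberg's exponent $1/2$. As far as we know, the published polynomial lower bounds for closed hyperbolic surfaces all concern arithmetic ones. They come from exponentially large multiplicities in the length spectrum. Bogomolny and Schmit \cite{bogschmit} observed such multiplicities for some non-arithmetic triangle groups, and Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{bcdt} proved them for a class of semi-arithmetic surfaces. These classes are again countable.

\subsection{Surfaces with an arithmetic piece}
In this paper we show that the remainder is polynomially large as soon as a large enough part of the surface is arithmetic. The rest of the surface can be deformed freely. For a Fuchsian group $\Lambda$ we denote by $\delta(\Lambda)$ its critical exponent.

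\begin{definition}
A finitely generated non-elementary Fuchsian group is \emph{of arithmetic type} if its hyperbolic elements have only $O(e^{R/2})$ distinct translation lengths in $[0,R]$.
\end{definition}

An element of translation length $\ell$ has trace $\pm2\cosh(\ell/2)$. Hence the condition holds if all traces are rational integers. By the bounded clustering property of \cite{luosarnak}, it also holds for subgroups of any arithmetic Fuchsian group. Put
\[
\alpha(\delta)=\frac{4\delta-3}{6-4\delta}.
\]
This function increases from $0$ to $1/2$ on $[3/4,1]$. In section \ref{sec3} we prove the following theorem.

\begin{theorem}\label{result1}
Assume that $\Gamma$ has a subgroup $\Lambda$ of arithmetic type, possibly of infinite index, with $\delta=\delta(\Lambda)>3/4$. Let $0<\beta<\alpha(\delta)$. Then the following hold for all sufficiently large $T$.

\noindent (a) We have
\[
\frac1T\int_0^T S(t)^2\,dt\ge T^{2\beta}.
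\]
(b) For $1/T\le w\le 1/(3\log T)$, with $S$ extended as an odd function,
\[
\frac1T\int_0^T\big(S(t+w)-S(t-w)\big)^2\,dt\ge w^2T^{2\beta}.
\]
(c) We have $\sup_{[0,T]}S\ge T^\beta$ and $\inf_{[0,T]}S\le -T^\beta$. In particular $S(T)=\Omega_\pm(T^\beta)$.
\end{theorem}

\begin{remark}
The left side of (b) is the number variance for windows that contain about $Tw$ eigenvalues. It exceeds a power of $T$ when $T^{-\beta/2}\le w\le 1/(3\log T)$, so the prediction $O(\log T)$ fails in this whole range.
\end{remark}

To obtain families we use subsurfaces. Let $Y$ be a compact connected oriented hyperbolic surface of genus $g_Y$ with $q\ge1$ geodesic boundary components. It is the convex core of $\Lambda_Y\backslash\HH$ for a Fuchsian group $\Lambda_Y$, and we write $\delta(Y)=\delta(\Lambda_Y)$.

\begin{definition}
We call $Y$ an \emph{integral piece} if $\Lambda_Y$ has a subgroup of finite index all of whose traces are rational integers.
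\end{definition}

For $g\ge g_Y+q$, write the closed surface of genus $g$ as $Y\cup Z$, where $Z$ is connected and has positive genus. Choose Fenchel--Nielsen coordinates on the Teichm\"uller space $\T_g$ from a pants decomposition that contains $\partial Y$. Fixing the lengths of $\partial Y$, and the lengths and twists inside $Y$, defines the locus
\[
\T_g(Y)\subset\T_g,\qquad \operatorname{codim}\T_g(Y)=3|\chi(Y)|,
\]
of marked surfaces that contain the given $Y$. Its codimension does not depend on $g$, and all but countably many of its points are non-arithmetic. We write $dX$ for Lebesgue measure in these coordinates, both on $\T_g(Y)$ and on $\T_g$. On $\T_g$ this is the Weil--Petersson measure.

In section \ref{sec4} we deduce our main result.

\begin{theorem}\label{result2}
There is an absolute constant $C$ with the following properties.

\noindent (a) For every $0<\epsilon<1/2$ there is an integral piece $Y$ such that, for all $g\ge C/\epsilon$, the locus $\T_g(Y)$ has codimension at most $C/\epsilon$ and every $X\in\T_g(Y)$ satisfies
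\[
S_X(T)=\Omega_\pm\big(T^{1/2-\epsilon}\big).
\]
(b) There is an explicit integral piece $Y_*$, a one-holed torus, with $\delta(Y_*)>17/20$. For every $g\ge2$ the locus $\T_g(Y_*)$ has codimension three, and every $X\in\T_g(Y_*)$ satisfies
\[
S_X(T)=\Omega_\pm\big(T^{2/13}\big).
\]
(c) Let $X_0$ be any arithmetic surface of genus $g\ge C$. Every surface $X$ obtained from $X_0$ by a twist along a shortest closed geodesic satisfies
\[
S_X(T)=\Omega_\pm\big(T^{1/2-C(\log g)/g}\big).
\]
In each case all conclusions of Theorem \ref{result1} hold with the exponent shown.
\end{theorem}

If (\ref{randolconj}) is true, then $1/2$ in part (a) cannot be replaced by a larger number. Part (b) also affects averages over the whole moduli space, starting from a moment that does not depend on the genus.

\begin{corollary}\label{result3}
Let $g\ge2$, $p\ge2$, and let $U\subset\T_g$ be a relatively compact open set that meets $\T_g(Y_*)$. For all sufficiently large $T$,
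\[
\int_U\frac1T\int_0^T|S_X(t)|^p\,dt\,dX\ge T^{2p/13-3}.
\]
In particular, the moments of order $p\ge20$ grow at least like a power of $T$.
\end{corollary}

In section \ref{sec5} we average over twists along closed geodesics outside $Y$. This gives a larger exponent for generic points of the locus.

\begin{theorem}\label{result4}
Let $Y$ be an integral piece with $\delta=\delta(Y)>3/4$, let $g\ge g_Y+q$, and let $0<\beta<2\delta-3/2$.

\noindent (a) For every non-empty open set $U\subset\T_g(Y)$ and all sufficiently large $T$,
\[
\int_U\frac1T\int_0^TS_X(t)^2\,dt\,dX\ge T^{2\beta}.
\]
(b) For every $X$ in a dense $G_\delta$ subset of $\T_g(Y)$ we have $S_X(T)=\Omega_\pm(T^\beta)$.

\noindent For $Y=Y_*$ one can take $\beta=1/5$.
\end{theorem}

\begin{remark}
The threshold $3/4$ and the exponent $2\delta-3/2$ appear in the work of Jakobson and Naud \cite{jakobsonnaud}, which is the closest to ours. They adapted Selberg's argument to infinite-index subgroups $\Lambda$ of arithmetic groups and obtained lower bounds for the resonances of the infinite-area surface $\Lambda\backslash\HH$. The idea of exploiting length multiplicities in such subgroups is theirs. In their setting every closed geodesic comes from $\Lambda$. In ours the geodesics of $\Lambda$ form an exponentially small proportion, and we must show that the others do not cancel their contribution. We do this by positivity in Theorem \ref{result1} and by the convexity of length functions in Theorem \ref{result4}.
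\end{remark}

\begin{remark}
We prove no upper bounds, and we do not claim that $2\delta-3/2$ is the exact exponent. Our loci have measure zero, so the results are consistent with the bound $O_\epsilon(T^\epsilon)$ for almost every surface.
\end{remark}

\section{Spectral theory and closed geodesics}

\subsection{The trace formula}
Let $\Lambda$ be a finitely generated non-elementary Fuchsian group without elliptic or parabolic elements. For $\ell>0$ put
\[
m_\Lambda(\ell)=\sum_{\{\gamma\}:\ \ell(\gamma)=\ell}\ell(\gamma_0).
\]
The sum is over the conjugacy classes of $\Lambda$ of translation length $\ell$, and $\gamma_0$ is the primitive element of which $\gamma$ is a positive power.

Let $f\in C_c^\infty(\R)$ be real and even, and let $h(t)=\int_\R f(u)e^{itu}\,du$. The Selberg trace formula \cite{hejhal} states that
\[
\sum_jh(t_j)=\frac{\vol(X)}{2\pi}\int_0^\infty h(t)\,t\tanh(\pi t)\,dt+G(f),
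\]
where
\[
G(f)=G_X(f)=\sum_{\ell>0}\frac{m_\Gamma(\ell)}{2\sinh(\ell/2)}f(\ell).
\]
We subtract the small eigenvalues and set
\[
D(f)=D_X(f)=G(f)-\sum_{\lambda_j\le1/4}h(t_j).
\]
From now on $S$ is extended to an odd function. The trace formula and an integration by parts give
\begin{equation}\label{identity}
D(f)=\int_0^\infty h\,dS=-\int_0^\infty h'(t)S(t)\,dt=-\frac12\int_\R h'(t)S(t)\,dt .
\end{equation}
We need only the crude bounds
\begin{equation}\label{crude}
S(t)\ll1+t^2,\qquad \#\{j:\lambda_j\le1/4\}\ll1 .
\end{equation}
By the min-max principle they are uniform on compact subsets of $\T_g$, where the metrics are uniformly bi-Lipschitz.

\subsection{The test functions and the remainder}
Fix constants $C_0,C_1,\dots$. For $R\ge10$ and $V\ge e^{R/2}$, we call a real even function $f\in C_c^\infty(\R)$ \emph{$(R,V)$-admissible} if it is supported in $R-1\le|u|\le R+2$ and $|f^{(j)}|\le C_jV^j$ for all $j\ge0$.

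\begin{proposition}\label{duality}
Let $f$ be $(R,V)$-admissible, let $\epsilon>0$, and put $T=V^{1+\epsilon}$.

\noindent (a) We have
\[
|D(f)|\ll R\,\|f\|_2\Big(\int_0^TS(t)^2dt\Big)^{1/2}+1 .
\]
(b) For $1/T\le w\le1/(3\log T)$,
\[
|D(f)|\ll w^{-1}\|f\|_2\Big(\int_0^T\big(S(t+w)-S(t-w)\big)^2dt\Big)^{1/2}+1 .
\]
(c) For either sign, with $M_\pm=1+\sup_{[0,3T]}(\pm S)$,
\[
|D(f)|\ll R\,\|f\|_2\,T^{1/2}M_\pm+1 .
\]
The implied constants depend on $X$, $\epsilon$ and the $C_j$. In (a) they are uniform for $X$ in a compact subset of $\T_g$.
\end{proposition}

\begin{proof}
(a) The function $h'$ is the Fourier transform of $iuf(u)$. Hence $\|h'\|_2\ll R\|f\|_2$, and $h'(t)\ll_jR(V/|t|)^j$ for every $j$. Since $R\le2\log V$, a large choice of $j$ gives
\begin{equation}\label{tail}
\int_T^\infty|h'(t)|(1+t^2)\,dt\ll1 .
\end{equation}
We apply Cauchy--Schwarz to the range $[0,T]$ in (\ref{identity}), and (\ref{crude}) and (\ref{tail}) to the rest.

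(b) On the support of $f$ we have $w|u|\le(R+2)/(3\log T)\le1$. Therefore $u/\sin(wu)$ and each of its derivatives are $O(1/w)$ there. The even function
\[
h_w(t)=\int_\R\frac{uf(u)}{2\sin(wu)}e^{itu}\,du
\]
satisfies $\|h_w\|_2\ll w^{-1}\|f\|_2$ and $h_w(t)\ll_jw^{-1}(V/|t|)^j$. Moreover $h_w(t+w)-h_w(t-w)=h'(t)$. Thus (\ref{identity}) becomes
\[
D(f)=\int_0^\infty h_w(t)\big(S(t+w)-S(t-w)\big)\,dt .
\]
We conclude as in (a), using $w\ge1/T$ for the range $t>T$.

(c) Choose a real even $\psi\in C_c^\infty(\R)$ whose support contains no length of a closed geodesic, such that $\phi(t)=\int\psi(u)e^{itu}du$ is non-negative on $\R$ and at least $1$ on $[-1,1]$. A multiple of the convolution square of a narrow non-negative even bump function will do. For $s\in\R$ let $f_s(u)=2\psi(u)\cos(su)$. Its transform is $\phi(t-s)+\phi(t+s)$, and $G(f_s)=0$. Only the small eigenvalues contribute to $D(f_s)$, so (\ref{identity}) gives
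\[
\frac{d}{ds}\int_\R\phi(t-s)S(t)\,dt=D(f_s)\ll(1+|s|)^{-2}.
\]
It follows that $\int\phi(t-s)S(t)\,dt=O(1)$ uniformly in $s$.

Let $0\le s\le2T$. For $t\notin[0,3T]$ we have $|t|\le3|t-s|$, so these $t$ contribute $O(1)$ to $\int\phi(t-s)|S(t)|\,dt$. Using $|S|=2\max(\pm S,0)\mp S$ we obtain
\begin{equation}\label{localL1}
\int_{s-1}^{s+1}|S(t)|\,dt\le\int_\R\phi(t-s)|S(t)|\,dt\ll M_\pm .
\end{equation}
As $S$ is odd, this holds for all $|s|\le2T$.

Fix $\chi\in C_c^\infty((-2,3))$ equal to $1$ on $[-1,2]$, and put
\[
\rho(t)=\frac1{2\pi}\int_\R\chi(|u|-R)e^{itu}\,du .
\]
Then $\rho$ is even, $h'*\rho=h'$, and $\rho(t)\ll_j(1+|t|)^{-j}$ uniformly in $R$. Hence
\[
D(f)=-\int_0^\infty h'(t)\,(S*\rho)(t)\,dt .
\]
By (\ref{localL1}) and (\ref{crude}) we have $S*\rho\ll M_\pm$ on $[0,T]$, and $(S*\rho)(t)\ll1+t^2$ everywhere. Cauchy--Schwarz and (\ref{tail}) finish the proof.
\end{proof}

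\subsection{Some auxiliary lemmas}
The groups in the first lemma are finitely generated, non-elementary, and without elliptic or parabolic elements. Their convex cores are therefore compact.

\begin{lemma}\label{counting}
(a) With $\delta=\delta(\Lambda)$ we have $\sum_{\ell\le R}m_\Lambda(\ell)\sim e^{\delta R}/\delta$. In particular,
\[
\sum_{R<\ell\le R+1}m_\Lambda(\ell)\asymp e^{\delta R}
\]
for large $R$.

\noindent (b) If $\Lambda'\subset\Lambda$, there is a constant $d$ such that $m_{\Lambda'}(\ell)\le d\,m_\Lambda(\ell)$ for all $\ell$.
\end{lemma}

\begin{proof}
Part (a) is the prime geodesic theorem. See \cite{hejhal} for cocompact groups and \cite{guillope,lalley} for the others.

For (b), note that $m_\Lambda(\ell)$ is the total length of the set of unit tangent vectors of $\Lambda\backslash\HH$ fixed by the geodesic flow at time $\ell$. The covering $\Lambda'\backslash\HH\to\Lambda\backslash\HH$ commutes with the flows, so it maps fixed vectors to fixed vectors and preserves length along orbits. All fixed vectors for $\Lambda'$ lie over its convex core. Since this core is compact, the covering is at most $d$-to-one on it for some $d$.
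\end{proof}

The second lemma bounds the critical exponent from below. We use the Lobachevsky function $L(\theta)=-\int_0^\theta\log|2\sin u|\,du$, which satisfies $|L(\theta)|\le L(\pi/6)<0.5075$, see \cite{milnor}.

\begin{lemma}\label{rayleigh}
Let $Y$ be a compact connected hyperbolic surface with geodesic boundary of total length $B>0$. Let $\pi/2\le\theta_0<\pi$ satisfy $|\cot\theta_0|<1/\sinh(b/2)$ for each boundary length $b$, and put
\[
Q=\frac{B}{\theta_0}\left(\vol(Y)+B\Big(\frac{2\log(2\sin\theta_0)}{\theta_0}+\frac{2L(\theta_0)}{\theta_0^2}\Big)\right)^{-1}.
\]
If $Q<1/4$, then $\delta=\delta(Y)$ satisfies $\delta>1/2$ and $\delta(1-\delta)\le Q$. In particular, if $B/\vol(Y)<\pi/8$, then
\begin{equation}\label{simplebound}
1-\delta\le\frac{4B}{\pi\vol(Y)} .
\end{equation}
\end{lemma}

\begin{proof}
The complete surface $\Lambda_Y\backslash\HH$ is $Y$ with a funnel attached to each boundary geodesic. The bottom of its spectrum is $\delta(1-\delta)$ if $\delta>1/2$ and $1/4$ otherwise \cite{patterson,sullivan}. It therefore suffices to find a function in $H^1$ with Rayleigh quotient $Q$.

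Near a boundary geodesic of length $b$ use the coordinates $z=e^{r+i\theta}$ with $r\in\R/b\Z$. The metric is $(dr^2+d\theta^2)/\sin^2\theta$, and the funnel is $0<\theta<\pi/2$. By the collar lemma \cite{buser}, the regions $\pi/2\le\theta\le\theta_0$ embed disjointly in $Y$. Their total area is $B|\cot\theta_0|$.

Let $F=\theta/\theta_0$ on the regions $0<\theta\le\theta_0$, and $F=1$ on the rest of $Y$. Then $\int|\nabla F|^2=B/\theta_0$ and
\[
\int F^2=\vol(Y)-B|\cot\theta_0|+\frac{B}{\theta_0^2}\int_0^{\theta_0}\frac{\theta^2\,d\theta}{\sin^2\theta}.
\]
Two integrations by parts show that the last integral equals
\[
\theta_0^2|\cot\theta_0|+2\theta_0\log(2\sin\theta_0)+2L(\theta_0).
\]
So the Rayleigh quotient of $F$ is $Q$. For $\theta_0=\pi/2$ we have $\int F^2\ge\vol(Y)$ and hence $Q\le2B/(\pi\vol(Y))$. This gives (\ref{simplebound}).
\end{proof}

\section{The mean square result and the $\Omega$-result}\label{sec3}

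In this section we prove Theorem \ref{result1}. We use a non-negative test function concentrated in short intervals around the lengths of $\Lambda$. The intervals are so short that the geodesics of $\Lambda$ alone exceed the expected contribution of all geodesics of $X$.

\subsection{The test function}
Let $R$ be large and put
\begin{equation}\label{choiceV}
V=Ke^{(3/2-\delta)R},
\end{equation}
where the constant $K\ge1$ is chosen below. Since $\delta\le1$, we have $V\ge e^{R/2}$.

Let $\mathcal L$ be the set of translation lengths of $\Lambda$ in $(R,R+1]$. By hypothesis $\#\mathcal L\ll e^{R/2}$. Let $\mathcal L'\subset\mathcal L$ be a maximal subset whose points are at mutual distance greater than $1/(4V)$. Fix $k\in C_c^\infty((-1,1))$ with $0\le k\le1$ and $k=1$ on $[-1/2,1/2]$, and define
\[
f(u)=\sum_{\ell'\in\mathcal L'}k\big(V(|u|-\ell')\big).
\]
At most eight terms are non-zero at any point. Hence $f$ is $(R,V)$-admissible and
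\begin{equation}\label{norms}
\|f\|_2^2\le8\|f\|_1\ll e^{R/2}/V,
\end{equation}
with constants independent of $K$. By the maximality of $\mathcal L'$,
\begin{equation}\label{atleastone}
f(u)\ge1\quad\text{whenever }\operatorname{dist}(u,\mathcal L)\le1/(4V).
\end{equation}

\subsection{Proof of Theorem \ref{result1}}
All terms of $G(f)$ are non-negative. Keeping only the lengths in $\mathcal L$, and using (\ref{atleastone}) and both parts of Lemma \ref{counting}, we get
\begin{equation}\label{geomlower}
G(f)\ge\frac1d\sum_{\ell\in\mathcal L}\frac{m_\Lambda(\ell)}{2\sinh(\ell/2)}\ge c_1e^{(\delta-1/2)R}.
\end{equation}
If $\lambda_j\le1/4$, then $t_j$ is purely imaginary with $|t_j|\le1/2$, so $|h(t_j)|\le e^{(R+2)/2}\|f\|_1$. By (\ref{crude}), (\ref{norms}) and (\ref{choiceV}),
\[
\sum_{\lambda_j\le1/4}|h(t_j)|\le c_2\frac{e^R}{V}=\frac{c_2}{K}e^{(\delta-1/2)R}.
\]
The positive constants $c_1,c_2$ do not depend on $R$ or $K$. With $K=\max(1,2c_2/c_1)$ we obtain
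\[
D(f)\ge\tfrac12c_1e^{(\delta-1/2)R}.
\]
In particular $D(f)\to\infty$, so the terms $+1$ in Proposition \ref{duality} can be absorbed. Since $\alpha(\delta)=(\delta-3/4)/(3/2-\delta)$, the bound (\ref{norms}) gives
\[
\frac{D(f)}{V^{1/2}\|f\|_2}\gg e^{(\delta-3/4)R}\gg V^{\alpha(\delta)} .
\]

Choose $\beta'\in(\beta,\alpha(\delta))$, and then $\epsilon>0$ with $\alpha(\delta)-\epsilon/2>(1+\epsilon)\beta'$. Given a large $T$, define $V$ by $T=V^{1+\epsilon}$ and $R$ by (\ref{choiceV}). Then
\[
\frac{D(f)}{R\,T^{1/2}\|f\|_2}\gg\frac{V^{\alpha(\delta)-\epsilon/2}}{\log V}\gg T^{\beta'} .
\]
Parts (a) and (b) of the theorem now follow from the corresponding parts of Proposition \ref{duality}. Part (c) of the proposition gives $\sup_{[0,3T]}(\pm S)\gg T^{\beta'}$ for both signs. Replacing $T$ by $T/3$ proves part (c) of the theorem. \qed

\section{$\Omega$-results on loci of bounded codimension}\label{sec4}

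If $X$ contains an integral piece $Y$, then $\Gamma$ contains a conjugate of $\Lambda_Y$. A subgroup of finite index has the same critical exponent, so $\Gamma$ has a subgroup of arithmetic type with exponent $\delta(Y)$. To apply Theorem \ref{result1} it remains to find pieces with large $\delta(Y)$.

\subsection{Exponents close to $1/2$}
We prove parts (a) and (c) of Theorem \ref{result2}. For $3/4<\delta\le1$ we have
\begin{equation}\label{gap}
\frac12-\alpha(\delta)=\frac{6(1-\delta)}{6-4\delta}\le3(1-\delta).
\end{equation}

(a) Fix a closed surface $X_1$, of genus $g_1$, whose group has integer traces. For example, take a torsion-free subgroup of finite index in the group of units of norm one of an order in an indefinite quaternion division algebra over $\Q$, see \cite{katok}. Fix a non-separating simple closed geodesic $c$ on $X_1$.

Cut $X_1$ along $c$ and join $n$ copies of the result in a chain, using the original gluing map. The surface $Y_n$ obtained in this way embeds in an infinite cyclic cover of $X_1$, so it is an integral piece. It has genus $n(g_1-1)$, area $n\vol(X_1)$, and two boundary components of length $\ell(c)$. By (\ref{simplebound}) and (\ref{gap}), for large $n$,
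\[
\alpha(\delta(Y_n))\ge\frac12-O\Big(\frac1n\Big).
\]
The locus $\T_g(Y_n)$ is defined for $g\ge n(g_1-1)+2$ and has codimension $6n(g_1-1)$. We choose $n\ll1/\epsilon$ such that $\alpha(\delta(Y_n))>1/2-\epsilon$, and apply Theorem \ref{result1}.

(c) A shortest closed geodesic $c$ of $X_0$ is simple and has length at most $2\log(4g-2)$, see \cite{buser}. Cut along $c$ and let $Y$ be a component of largest area. Then $\vol(Y)\ge2\pi(g-1)$ and $\partial Y$ has length at most $2\ell(c)$. By (\ref{simplebound}), $1-\delta(Y)\ll(\log g)/g$ for large $g$. The group $\Lambda_Y$ lies in an arithmetic group, so it is of arithmetic type. A twist along $c$ does not change $Y$. The claim follows from (\ref{gap}) and Theorem \ref{result1}. \qed

\subsection{An explicit case: a one-holed torus}
We prove part (b) of Theorem \ref{result2}. By a theorem of Fricke (see \cite{goldman}), for any $x,y,z>2$ with $x^2+y^2+z^2<xyz$ there are $A_1,A_2\in\mathrm{SL}_2(\R)$ with
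\[
\tr A_1=x,\qquad\tr A_2=y,\qquad\tr A_1A_2=z
\]
that generate the group of a one-holed torus with geodesic boundary. The boundary length $b$ is given by $2\cosh(b/2)=xyz-x^2-y^2-z^2+2$. The trace of every word in $A_1,A_2$ is a polynomial in $x,y,z$ with integer coefficients.

Let $Y_*$ be the torus with
\[
(x,y,z)=(3,\,2\sqrt2,\,3\sqrt2).
\]
Here $x^2+y^2+z^2=35$ and $xyz=36$. Replacing $A_2$ by $-A_2$ changes the signs of $y$ and $z$. Hence the trace polynomial of a word is even or odd in $(y,z)$ according to the parity of its exponent sum in $A_2$. The traces of $\Lambda_{Y_*}$ therefore lie in $\Z$ on a subgroup of index two, and in $\sqrt2\,\Z$ on its complement. So $Y_*$ is an integral piece, and $\Lambda_{Y_*}$ itself is of arithmetic type.

We have $2\cosh(b/2)=3$. Thus $1.924<b<1.925$ and $1/\sinh(b/2)=2/\sqrt5>0.894$. Since $|\cot2.3|=0.8934\ldots$, we may take $\theta_0=2.3$ in Lemma \ref{rayleigh}. From $\log(2\sin2.3)>0.3997$ we get
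\[
\frac{2\log(2\sin\theta_0)}{\theta_0}+\frac{2L(\theta_0)}{\theta_0^2}>\frac{0.7994}{2.3}-\frac{1.015}{5.29}>0.155 .
\]
Hence
\[
Q<\frac{1.925/2.3}{2\pi+0.155\cdot1.924}<0.1272<\frac{17}{20}\cdot\frac3{20},
\]
and $\delta(Y_*)>17/20$. Finally $\alpha(17/20)=2/13$ and $3|\chi(Y_*)|=3$, so Theorem \ref{result1} gives the claim. \qed

\subsection{Proof of Corollary \ref{result3}}
We use Wolpert's inequality \cite{wolpert1}: a $\kappa$-quasiconformal map between closed hyperbolic surfaces changes the length of the geodesic in each free homotopy class by a factor at most $\kappa$.

Write the coordinates of $\T_g$ as $(\xi,\zeta)$ with $\xi\in\R^3$, so that $\T_g(Y_*)=\{\xi=\xi_0\}$. Fix a compact box in $U$ centred at a point of this locus. In this box the Teichm\"uller distance between $(\xi,\zeta)$ and $(\xi_0,\zeta)$ is $O(|\xi-\xi_0|)$.

Take $\Lambda=\Lambda_{Y_*}$ and $2/13<\beta<\alpha(\delta(Y_*))$, and let $R,V,f$ be as in section \ref{sec3}. Suppose that $|\xi-\xi_0|\le c/(RV)$ with a small constant $c>0$. Then the length of each closed geodesic of $Y_*$ with length in $(R,R+1]$ changes by at most $1/(4V)$. These geodesics represent distinct conjugacy classes of $\Gamma$. By (\ref{atleastone}), the lower bound $G_X(f)\gg e^{(\delta-1/2)R}$ of (\ref{geomlower}) holds uniformly for all such $X=(\xi,\zeta)$.

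The bounds (\ref{crude}) and Proposition \ref{duality}(a) are uniform on the box, so we can use the same $K$ for all these surfaces. Thus, for large $T$, we have $T^{-1}\int_0^TS_X^2\ge T^{2\beta}$ on a set of measure $\gg(RV)^{-3}\gg T^{-3}$. H\"older's inequality shows that the integral in the corollary is $\gg T^{p\beta-3}$, which proves it. \qed

\section{$\Omega$-results on average over twists}\label{sec5}

In this section we prove Theorem \ref{result4}. Write $\Lambda=\Lambda_Y$. We now use a test function that varies only on the scale $e^{-R/2}$, and we give up its positivity. Let $\Psi$ be the Fej\'er kernel with its mean removed:
\[
\Psi(x)=\sum_{0<|\nu|<N}\Big(1-\frac{|\nu|}{N}\Big)e^{2\pi i\nu x}.
\]
Then $\Psi\ge-1$ on $\R$ and $\Psi=N-1$ on $\Z$. The integer $N$ will depend only on $Y$. Fix $k\in C_c^\infty((-1,2))$ with $0\le k\le1$ and $k=1$ on $[0,1]$, and put
\[
f_R(u)=k(|u|-R)\,\Psi\big(2\cosh(u/2)\big).
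\]
This function is $(R,V)$-admissible with $V=e^{R/2}$, and $\|f_R\|_2\ll1$.

The function $\Psi$ has a bounded primitive. For $0\le\sigma\le1/2$, the function $k(u-R)\cosh(\sigma u)/\sinh(u/2)$ has total variation $O(1)$. One integration by parts therefore shows that $h(t_j)\ll1$ for every $\lambda_j\le1/4$. Hence
\begin{equation}\label{DG}
D_X(f_R)=G_X(f_R)+O(1),
\end{equation}
uniformly for $X$ in compact sets.

For $X\in\T_g(Y)$ we write $G_X(f_R)=G^0+G^1_X$. Here $G^0$ is the contribution of the closed geodesics contained in $Y$, and $G^1_X$ is that of the others. This division of the conjugacy classes does not depend on $X$.

\subsection{The contribution of the geodesics inside $Y$}
The term $G^0$ does not depend on $X$. By the two properties of $\Psi$,
\[
G^0\ge N\sum_{2\cosh(\ell/2)\in\Z}\frac{m_\Lambda(\ell)k(\ell-R)}{2\sinh(\ell/2)}-\sum_{\ell}\frac{m_\Lambda(\ell)k(\ell-R)}{2\sinh(\ell/2)} .
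\]
Apply Lemma \ref{counting} to a subgroup $\Lambda'\subset\Lambda$ of finite index with integer traces. It shows that the first sum is at least $c_3e^{(\delta-1/2)R}$. The second sum is at most $c_4e^{(\delta-1/2)R}$. Both constants are positive and depend only on $Y$. We fix $N$ with $Nc_3-c_4\ge2$. Then, for large $R$,
\begin{equation}\label{inside}
G^0\ge2e^{(\delta-1/2)R}.
\end{equation}

\subsection{The contribution of the other geodesics}
Since $Z$ has positive genus, it contains non-peripheral simple closed geodesics $a_1,\dots,a_m$ that fill it. This means that each component of the complement of their union in $Z$ is a disc or an annulus adjacent to $\partial Z$. In particular, each $a_i$ crosses some $a_j$. The twist along $a_i$ defines a smooth flow on $\T_g(Y)$ whose vector field $\partial_i$ vanishes nowhere. We write $\ell_\gamma(X)$ for the length of the class $\gamma$ on $X$.

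\begin{lemma}\label{convex}
Every $X_0\in\T_g(Y)$ has a neighbourhood $W$ and a constant $c_5>0$ with the following property. For every closed geodesic $\gamma$ not contained in $Y$ there is an index $i$ such that $\partial_i^2\ell_\gamma\ge c_5$ on $W$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is primitive. It crosses some $a_i$ transversally. Otherwise it would lie in a component of the complement of $\bigcup a_i$. It would then be freely homotopic into $Y$, and hence contained in $Y$.

Work first on $X_0$. If $\gamma$ crosses $a_i$ at a sufficiently small angle, then it follows $a_i$ closely for more than a full period. In that case it crosses some $a_j$ at nearly the angle between $a_i$ and $a_j$. So there is $\theta_1>0$, independent of $\gamma$, such that $\gamma$ crosses some $a_i$ at an angle in $[\theta_1,\pi-\theta_1]$.

Lift this crossing to $\HH$. The four endpoints of the two lifts make $\HH$ a quadrilateral. Its conformal modulus depends only on the angle, through a homeomorphism $(0,\pi)\to(0,\infty)$. A $2$-quasiconformal map changes the modulus by a factor at most $2$. Let $W$ be a neighbourhood of $X_0$ all of whose points are $2$-quasiconformal to $X_0$. Then the angle of the corresponding crossing stays in $[\theta_2,\pi-\theta_2]$ on $W$, where $\theta_2>0$ depends only on $\theta_1$.

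Wolpert's formula for the second twist derivative \cite{wolpert2} reads
\[
\partial_i^2\ell_\gamma=\sum_{P,P'}\frac{\cosh(\ell_\gamma/2-d_{PP'})}{2\sinh(\ell_\gamma/2)}\sin\theta_P\sin\theta_{P'} .
\]
Here $P,P'$ run over the crossings of $\gamma$ with $a_i$, the angle at $P$ is $\theta_P\in(0,\pi)$, and $d_{PP'}$ is the distance from $P$ to $P'$ along $\gamma$. All terms are positive. The diagonal term of the chosen crossing is at least $\frac12\sin^2\theta_2$.
\end{proof}

\begin{proposition}\label{outside}
Let $U\subset\T_g(Y)$ be open and non-empty, and let $\eta>0$. There is a non-negative $\omega\in C_c^\infty(U)$ with $\int\omega\,dX=1$ such that
\[
\int\omega(X)\,G^1_X\,dX\ll R\,e^{(1/4+\eta)R}.
\]
\end{proposition}

\begin{proof}
Take $X_0\in U$ and a neighbourhood $W\subset U$ as in Lemma \ref{convex}. By Wolpert's inequality we may shrink $W$ so that $\ell_\gamma(X_0)\le(1+\eta)\ell_\gamma(X)$ for all $\gamma$ and all $X\in W$. For each $i$ choose a coordinate box around $X_0$, inside $W$, in which $\partial_i$ is the derivative in the first coordinate $\tau$. Let $\omega$ be supported in the intersection of these boxes.

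Only classes with $\ell_\gamma(X_0)\le(1+\eta)(R+2)$ contribute, and there are $O(e^{(1+\eta)R})$ of them. Let $\gamma$ be one of them, not contained in $Y$, and suppose it is the $n$-th power of a primitive class. Its contribution is a combination, with bounded coefficients, of the integrals
\[
I_\nu=\int\omega(X)\,\frac{\ell_\gamma\,k(\ell_\gamma-R)}{2n\sinh(\ell_\gamma/2)}\,e^{4\pi i\nu\cosh(\ell_\gamma/2)}\,dX,\qquad0<|\nu|<N .
\]
Choose $i$ by Lemma \ref{convex} and integrate first in $\tau$ in the $i$-th box. The function $\ell_\gamma$ is convex in $\tau$. The set where $R-1\le\ell_\gamma\le R+2$ is therefore a union of at most two intervals, on each of which $\ell_\gamma$ is monotone.

On these intervals the amplitude, including the smooth density of $dX$, has supremum and total variation $O(Re^{-R/2})$. For the phase we have
\[
\partial_\tau^2\big(2\cosh(\ell_\gamma/2)\big)\ge\sinh(\ell_\gamma/2)\,\partial_\tau^2\ell_\gamma\gg e^{R/2}.
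\]
Van der Corput's second derivative test \cite[Chapter VIII]{stein} gives $I_\nu\ll Re^{-3R/4}$, uniformly in $\gamma$. Summing over $\gamma$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{result4}}
Choose $0<\eta<\delta-3/4$. Let $U\subset\T_g(Y)$ be open and non-empty, and let $\omega$ be as in Proposition \ref{outside}. By (\ref{inside}), for all large $R$,
\begin{equation}\label{average}
\int\omega(X)\,G_X(f_R)\,dX>e^{(\delta-1/2)R}=V^{2\delta-1}.
\end{equation}
Put $T=V^{1+\epsilon}$, where $\epsilon>0$ satisfies $2\delta-3/2-\epsilon/2>(1+\epsilon)\beta$.

(a) We combine (\ref{average}) with (\ref{DG}) and Proposition \ref{duality}(a), and then apply Cauchy--Schwarz in $X$. This gives
\[
\Big(\int_U\frac1T\int_0^TS_X(t)^2\,dt\,dX\Big)^{1/2}\gg\frac{V^{2\delta-3/2-\epsilon/2}}{\log V}.
\]
By the choice of $\epsilon$, the left side exceeds $T^\beta$ for all large $T$.

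(b) For each $R$ the function $X\mapsto G_X(f_R)$ is continuous, since it is locally a finite sum of continuous functions. Hence, for every integer $n\ge10$, the set
\[
\mathcal U_n=\bigcup_{R\ge n}\big\{X\in\T_g(Y):G_X(f_R)>e^{(\delta-1/2)R}\big\}
\]
is open. The functions $f_R$ do not depend on $U$, so (\ref{average}) shows that $\mathcal U_n$ is dense. By Baire's theorem, $\bigcap_n\mathcal U_n$ is a dense $G_\delta$ set.

Let $X$ belong to this set. By (\ref{DG}) and Proposition \ref{duality}(c), there are arbitrarily large $T$ such that, for both signs,
\[
\sup_{[0,3T]}(\pm S_X)\gg\frac{V^{2\delta-3/2-\epsilon/2}}{\log V}\gg T^\beta .
\]
Hence $S_X(T)=\Omega_\pm(T^\beta)$. Finally, $\delta(Y_*)>17/20$ gives $2\delta(Y_*)-3/2>1/5$. \qed

\end{document}
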